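\documentclass[11pt]{amsart}
\usepackage{amssymb,bm}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\kk}{{\bm k}}
\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Cha}{\widehat{\operatorname{Ch}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
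\newcommand{\db}{\overline\partial}

\title[Regulators on unitary Shimura varieties]{Regulators on unitary Shimura varieties and near-central derivatives of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pi$ be a cuspidal representation of $\GL_n$ over an imaginary quadratic field, coming from a holomorphic form of top degree on a Shimura variety for $\U(n-1,1)$. For every $n\ge3$, under one local hypothesis, we prove Beilinson's regulator formula for the near-central derivative of a twist of its $L$-function by a Hecke character, up to an algebraic factor. The proof rests on a modularity theorem on $\U(n,1)$ for products of arithmetic special divisors with Poincar\'e bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper proves a regulator formula, of the shape conjectured by Beilinson, for standard $L$-functions of unitary groups of arbitrary rank.

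Bruinier, Howard, Kudla, Rapoport and Yang \cite{BHKRY} showed that the arithmetic special divisors on a Shimura variety for $\U(n-1,1)$ are the coefficients of a modular form. Their aim was a theta kernel whose arithmetic invariants are derivatives of $L$-functions, and the invariants they considered were heights. We show that the same divisors, taken on the generic fiber and at all levels, also account for a regulator on $K_1$.

\subsection{Statement of the main result}

Let $\kk\subset\C$ be an imaginary quadratic field, $V$ a hermitian space over $\kk$ of signature $(n-1,1)$ with $n\ge3$, and $G=\U(V)$. Write $S$ for the Shimura variety of $G$ at a neat level and $S^*$ for its toroidal compactification. Both are smooth over $\kk$ of dimension $n-1$.

Fix a conjugate symplectic Hecke character $\mu$ of $\kk$ of weight one, with the infinity type for which the theta one-forms of \S\ref{ss:albanese} are holomorphic. Put $\chi=\mu^{n-1}$. Attached to $\mu$ are a CM abelian variety $A$ over $\kk$ and a holomorphic one-form $\alpha$ on $A(\C)$ that is an eigenvector for the complex multiplication \cite{Liu}. We scale $\alpha$ to have algebraic periods. Let $\nu$ be the invariant form with $\int_A\overline\alpha\wedge\nu=1$ that pairs to zero with the other eigenlines in $H^1(A,\C)$.

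Let $\sigma$ be a tempered cuspidal representation of $G(\A)$. We assume:
\begin{enumerate}
\item[(H1)] $\sigma$ contains a nonzero $\eta\in H^0(S^*_{\Qb},\Omega^{n-1})$.
\item[(H2)] The base change $\Pi$ of $\sigma$ to $\GL_n(\A_\kk)$ is cuspidal.
\item[(H3)] At some prime $p_0$ that does not split in $\kk$, the representation $\sigma_{p_0}$ is not a theta lift, for the splitting character $\chi$, from a hermitian space of dimension $n-1$.
\end{enumerate}
By \cite{GI}, condition (H3) holds if $\chi_{p_0}$ is not a summand of the parameter of $\sigma_{p_0}$. The finite $L$-function $L(s,\Pi\otimes\chi^{-1})$ has center $s=1/2$. Its archimedean factor is $\prod_{i=0}^{n-1}\Gamma_\C(s+i)$, so it has a simple zero at $s=0$.

Set $X^*=S^*\times A^{n-1}$ and $\eta^\sharp=\overline\eta\boxtimes\nu\boxtimes\cdots\boxtimes\nu$. A \emph{chain} is a $\Qb$-linear combination of pairs $(C,u)$, where $C\subset X^*$ is a $\kk$-subvariety of codimension $n-1$ and $u\in\kk(C)^\times$. Chains with divisor zero represent the classes of the higher Chow group
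\[
\Ch^n(X^*,1)=H^{2n-1}_{\mathcal M}(X^*,\Qb(n)).
\]
The regulator paired with $\eta^\sharp$ is given by
\[
\reg(C,u)=\int_{C(\C)}\log|u|^2\cdot\eta^\sharp.
\]
Let $\Omega$ be the Chowla--Selberg period of $\kk$, normalized as in \S\ref{ss:notation}.

\begin{bigtheorem}\label{ThmA}
Assume {\rm(H1)--(H3)}. There is a class $\xi\in\Ch^n(X^*,1)$ such that
\[
\reg(\xi)=\pi^{-(n-1)(n-2)/2}\cdot\Omega^{-(n-1)^2}\cdot L'(0,\Pi\otimes\chi^{-1})\neq0.
\]
\end{bigtheorem}

\begin{remark}
The powers of $\pi$ and $\Omega$ are those predicted by Beilinson \cite{Bei}; see \S\ref{ss:beilinson}. Theorem \ref{ThmA} is thus the existence part of his conjecture, with coefficients in $\Qb$. We do not bound the rank of the motivic cohomology, and we do not prove that $\xi$ extends to an integral model. The infinity type of $\chi$ matches the extreme Hodge type $(n-1,0)$ of $\Pi$. Twists matching the interior Hodge types are not treated.
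\end{remark}

\begin{remark}
Let $n$ be odd, and let $E/\Q$ be an elliptic curve with multiplicative reduction at a prime that does not split in $\kk$. By \cite{NT} and the endoscopic classification \cite{KMSW}, the hypotheses can be met with $\Pi$ attached to $\mathrm{Sym}^{n-1}E$. The derivative in Theorem \ref{ThmA} is then $L'(n-1,\mathrm{Sym}^{n-1}E\times g)$, where $g$ is a CM newform of weight $n$. The cycle lies on $X^*$, and not on a power of $E$.
\end{remark}

Theorem \ref{ThmA} follows from a statement about coherent cohomology. Let $W$ be a hermitian space of signature $(n,1)$, let $Y\subset Y^*$ be a Shimura variety for $H=\U(W)$ and its compactification, and let $L$ be the line bundle of modular forms of weight $n$. In \S\ref{ss:theta} we lift $\overline\eta$ to a $\db$-closed $(0,1)$-form $\Theta$ on $Y$ with values in $L$. Put
\[
\cR=\reg\big(\Ch^n(X^*,1)\big)\subset\C.
\]

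\begin{bigtheorem}\label{ThmB}
Assume {\rm(H1)} and {\rm(H2)}. The class of $\Theta$ lies in
\[
\cR\otimes_{\Qb}H^1\big(Y^*_{\Qb},L(-\partial Y)\big).
\]
\end{bigtheorem}

Regulators are expected to govern the rational structure of coherent cohomology in irregular weight. See \cite{HP,Oh} for conjectures of this kind.

\subsection{Sketch of the proof, part I: modularity}

At a CM point of the upper half-plane, the Kudla--Millson theta series is a sum of products $f_1\wedge f_0$ of a holomorphic and an antiholomorphic one-form on $S$. These forms come from maps $S\to A$. The value of the generating series of special divisors at that point is therefore a combination of pullbacks of a Poincar\'e bundle, and so carries a canonical metric.

Take a CM point of $Y$, and split $W$ into $n+1$ orthogonal lines adapted to it. This gives one-forms $f_0,\dots,f_n$. We multiply the arithmetic divisor attached to $(f_1,f_0)$ by the Poincar\'e bundles attached to $f_2,\dots,f_n$, and obtain an arithmetic cycle of codimension $n$ on $X^*$. Along each special curve of $Y$, these cycles are the values of a non-holomorphic modular form whose $\db$-derivative is $\Theta$.

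Two things must then be shown. The cycle should not depend on the splitting of $W$. This is a form of Riemann's theta relations in the Chow group, and we deduce it from the convergence of a Fourier--Jacobi series of special cycles on $\U(2,1)$. Also, the forms on the special curves should glue. Both steps rest on one growth estimate. The outcome is that $\Theta$ becomes exact once $\C$ is mapped into the arithmetic Chow group. The kernel of that map consists of regulators, which gives Theorem \ref{ThmB}.

\subsection{Sketch of the proof, part II: the $L$-value}

Evaluate the theta kernel defining $\Theta$ at a CM point of $S$. Its complex conjugate is a sum of products of $n-1$ antiholomorphic one-forms on $Y$ with a holomorphic theta series. Up to an explicit period, it is therefore a rational class in the Serre dual of the space in Theorem \ref{ThmB}. The Rallis inner product formula computes its pairing with $\Theta$ in terms of $L(1,\Pi\otimes\chi^{-1})$.

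\subsection{The structure of the paper}

The one-forms and their divisors are introduced in \S\ref{s:forms}. In \S\ref{s:gluing} we prove the growth estimate and the gluing theorem, and in \S\ref{s:riemann} the Riemann relations. Theorem \ref{ThmB} is proved in \S\ref{s:modularity} and Theorem \ref{ThmA} in \S\ref{s:value}. Two calculations are deferred to \S\ref{s:appendix}.

\subsection{The cases of small rank, and earlier work}

For $n=1$ the analogue of Theorem \ref{ThmA} is Kronecker's limit formula. For $n=2$ it is a case of Beilinson's theorem on products of modular curves \cite{Bei}. For $n=3$, Pollack and Shah \cite{PS} treat the twists matching the Hodge type $(1,1)$, with a Whittaker period in the formula. There are related results of Ramakrishnan and Kings for Hilbert modular surfaces, and of Lemma and Cauchi--Lemma--Rodrigues Jacinto \cite{CLR} for Siegel varieties of genus two and three. These regulator formulas use Siegel units or Eisenstein classes together with a Rankin--Selberg integral special to small rank. Neither is used here.

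Several ideas below are borrowed. The theta one-forms are due to Kazhdan and Shimura, and the description of the Albanese variety to Murty--Ramakrishnan and Liu \cite{Liu}. The factorization of the Kudla--Millson form is used in \cite{BMM}, and its transgression comes from \cite{KM,BF}. Liu \cite{Liu2} introduced series on $\U(r+1,r)$ that mix special cycles with Albanese maps. Torsion points are used to prove convergence of Fourier--Jacobi series in \cite{BR}. Theorem \ref{ThmB} is modeled on results for harmonic Maass forms of weight one \cite{DL,Eh}, and our use of the inner product formula follows Harris \cite{Ha2}.

\subsection{Notation}\label{ss:notation}

We write $x\sim y$ if $x\in\Qb^\times y$. The period $\Omega>0$ is normalized so that a classical modular form of weight $r$ with algebraic coefficients takes values in $\Omega^r\Qb$ at points of $\kk$. An algebraic holomorphic differential on an elliptic curve with CM by $\kk$ has periods in $\pi\Omega\Qb$. Over $\Qb$, the variety $A$ is isogenous to a power of such a curve.

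Picard groups, Chow groups and the arithmetic Chow groups $\Cha$ of \cite{GS} are those of varieties over $\kk$, tensored with $\Qb$. We pass freely to deeper levels by pullback, dividing integrals by the degree of the cover. For a vector in a hermitian space, $Q(x)=(x,x)$.

We often compare systems of Hecke eigenvalues at almost all primes. Automorphic representations of definite unitary groups have isobaric base changes \cite{Mo}, and the cuspidal summands of an isobaric representation are determined by almost all of its Satake parameters \cite{JS}.

\section{Theta one-forms and special divisors}\label{s:forms}

\subsection{The Weil representation}

Let $U$ be a hermitian space of signature $(d,r)$ with $r\le1$. Let $\omega$ be the Weil representation of $G(\A)\times\U(U)(\A)$. It is split over $G$ by $\mu^{d-r}$, and over $\U(U)$ by a fixed character. Write $\cS(U)$ for the $\Qb$-valued Schwartz functions in the finite part of a Schr\"odinger model defined over $\Q$.

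A \emph{frame} of $U$ is an orthonormal basis $(e_1,\dots,e_d,e_0)$ of $U(\R)$. Here $e_0$ is the negative vector, and is absent if $r=0$. The frame is \emph{rational} if each of its vectors is a real multiple of a vector of $U$.

A frame $g$ of $V$ and a frame $h$ of $U$ determine a Fock model of $\omega_\infty$. It consists of the polynomials in
\[
z_{aj},\ v_j,\quad\text{and, if $r=1$,}\quad w_a,\ t\qquad(1\le a\le n-1,\ 1\le j\le d).
\]
At one pair of rational frames we take the polynomial $1$ to be a Gaussian $e^{\pi i\,{}^txZx}$, and we transport this normalization by the group action. At every pair of rational frames, $1$ is then an algebraic multiple of such a Gaussian with $Z$ algebraic. Each variable is that Gaussian times $\sqrt\pi$ times an algebraic linear form. The theta functions $\theta(g,h;\varphi\otimes\Phi)$, for $\varphi$ a polynomial and $\Phi\in\cS(U)$, are multiplicative in orthogonal decompositions of $U$ and of $V$.

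Each frame identifies the relevant symmetric domain with a unit ball. Let $\xi_a$ and $\upsilon_j$ be the coordinate differentials at the center, for $g$ and $h$ respectively. Up to fourth roots of unity, the derivations dual to $\xi_a$, $\overline\xi_a$ and $\overline\upsilon_j$ act by
\begin{equation}\label{fock}
\begin{gathered}
X_a=\sum_jz_{aj}v_j+\partial_{w_a}\partial_t,\qquad
\overline X_a=\sum_j\partial_{z_{aj}}\partial_{v_j}+w_at,\\
Y_j=\sum_a\partial_{z_{aj}}\partial_{w_a}+v_jt.
\end{gathered}
\end{equation}
See \cite{KM,BMM}. Terms involving absent variables are omitted.

\subsection{Algebraic structures}\label{ss:algebraic}

Suppose $r=1$, and let $\cD$ be the ball of negative lines in $U(\R)$. By a \emph{CM point} we mean a negative line defined over $\kk$.

The stabilizer $\U(d)\times\U(1)$ of the center acts on the variables $w_a$ by a character. Multiply it by the determinant of the representation of $\U(d)$ on the index $j$ of $z_{aj}$. The functions of $h$ transforming by the product are the sections of a homogeneous line bundle $L$ on $\cD$. As an $\mathrm{SU}(U)$-bundle, $L$ is the $n^{\rm th}$ power of the tautological bundle.

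We recall the $\Qb$-structures on arithmetic quotients of $\cD$ from \cite{Shi}. Let $h$ be a rational frame over a CM point $y$.
\begin{itemize}
\item A vector of $L_y$ is algebraic if and only if its value at $h$ lies in $\Omega^n\Qb$. We write $\epsilon(h)$ for the vector with value $\Omega^n$.
\item A cotangent vector at $y$ is algebraic if and only if its coefficients in the $\upsilon_j$ lie in $\pi\Omega^2\Qb$.
\end{itemize}
The second statement applies equally to $S$.

\subsection{The Albanese variety}\label{ss:albanese}

Put $\varpi=(\pi\Omega^n)^{1/2}$. For a hermitian line $e$ with a rational frame and $\Phi\in\cS(e)$, define a one-form on $S$ by
\[
f(\Phi)=\varpi^{-1}\sum_a\theta(z_{a1}\otimes\Phi)\,\xi_a
\qquad\text{or}\qquad
f(\Phi)=\varpi^{-1}\sum_a\theta(w_a\otimes\Phi)\,\overline\xi_a,
\]
according as $e$ is positive or negative. Forms of the first kind are holomorphic, and those of the second kind are their complex conjugates.

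We use the following facts from \cite[Theorem 1.1 and \S4]{Liu}. Forms of the first kind extend to $S^*$, and are $\C$-linear combinations of pullbacks $F^*\alpha$ by $\kk$-morphisms $F:S^*\to A$. As $e$ and $\mu$ vary, they span all holomorphic one-forms on $S^*$.

Let $M_+$ and $M_-$ be the $\Qb$-spans of the forms $F^*\alpha$ and $F^*\overline\alpha$, over all levels.

\begin{lemma}\label{lem:periods}
The form $f(\Phi)$ lies in $M_+$ if $e$ is positive, and in $M_-$ if $e$ is negative.
\end{lemma}

\begin{proof}
Take $e$ positive. At a rational frame of $V$, the value $\theta(z_{a1}\otimes\Phi)$ is $\sqrt\pi$ times a sum of products of $n$ unary theta series, evaluated at points of $\kk$. One factor has weight $3/2$ and the others have weight $1/2$. So the coefficients of $f(\Phi)$ lie in $\Omega\Qb$, and $\pi\Omega f(\Phi)$ is defined over $\Qb$. Since this form comes from $A$, its periods lie in $\pi\Omega\Qb$. Thus $f(\Phi)$ has algebraic periods, as the forms $F^*\alpha$ do, and the claim follows.
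\end{proof}

\begin{lemma}\label{lem:orthogonal}
If $f_2,\dots,f_n$ are holomorphic one-forms on $S^*$, then $f_2\wedge\cdots\wedge f_n\wedge\overline\eta$ has integral zero on every component of $S^*(\C)$.
\end{lemma}

\begin{proof}
We may suppose that $f_2$ is supported on one component. The product $f_2\wedge\cdots\wedge f_n$ is a finite sum of theta lifts from definite unitary groups in $n-1$ variables. The Hecke eigenvalues of such a lift are those of an isobaric sum having a Hecke character as a summand. By (H2) they differ from those of $\eta$.
\end{proof}

At a split prime $p$ not dividing the level, an unramified representation of $G(\Q_p)$ is described by a multiset of $n$ Satake parameters. Put $[m]=\{p^{(m-1)/2},p^{(m-3)/2},\dots,p^{(1-m)/2}\}$. The multisets occurring in $H^0(S^*)$ have the form $u[n]$ with $|u|=1$. By the unramified theta correspondence, those occurring in $H^1(S^*)$ have the form
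\begin{equation}\label{satake}
\{x\}\cup u[n-1],\qquad|x|=|u|=1.
\end{equation}
Moreover $x\ne1$, since $x$ is the value at a split prime of a Hecke character of nonzero infinity type.

These two kinds of multisets are distinct. Hence the surjection
\[
\mathrm{Mor}_\kk(S^*,A)\otimes\Qb\to\mathrm{Hom}_\kk(\mathrm{Alb}(S^*),A)\otimes\Qb
\]
has a unique $G(\A_f)$-equivariant section, in the limit over levels. Using it, we lift each $f\in M_\pm$ to an element $F_f$ of the source, lying in the eigenspace for the complex multiplication that corresponds to $\alpha$ or $\overline\alpha$.

Let $x\in V$ be positive, and let $S'\to S$ be the Shimura variety of $x^\perp$. Then $\cS(e)=\cS_x(e)\otimes\cS'(e)$, where the factors are formed with $\kk x$ and $x^\perp$ in place of $V$. Let $\theta_x$ be the linear form $\Phi_x\mapsto\theta(1\otimes\Phi_x)$ on $\cS_x(e)$.

\begin{lemma}\label{lem:restriction}
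The restriction of $F_{f(\Phi_x\otimes\Phi')}$ to $S'$ equals $\Omega^{-1/2}\theta_x(\Phi_x)F'(\Phi')$, where $F'(\Phi')$ is an equivariant lift of the one-form $f(\Phi')$ on $S'$. Such a lift is unique.
\end{lemma}

\begin{proof}
The identity of one-forms follows from multiplicativity of theta functions. It remains to see that every $\U(x^\perp)(\A_f)$-equivariant map from $\cS'(e)$ to the locally constant maps $S'\to A$ is zero. Each vector of the target has a finite orbit. At a split prime the source is a space of Schwartz functions on $\Q_p^{n-1}$. Its $\mathrm{SL}_{n-1}(\Q_p)$-invariant linear forms are spanned by evaluation at $0$ and integration. The group $\GL_{n-1}(\Q_p)$ acts on these by characters of absolute value $|\det|^{\pm1/2}$, so the map vanishes.
\end{proof}

\subsection{Poincar\'e bundles}

Let $\widehat{\mathcal P}\in\Cha^1(A\times A)$ be the eigencomponent of a rigidified Poincar\'e bundle, with its canonical metric, scaled to have curvature $\alpha\boxtimes\overline\alpha$. It is biadditive. For $f\in M_+$ and $f_0\in M_-$ we may therefore define
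\[
\widehat D(f,f_0)=(F_f,F_{f_0})^*\widehat{\mathcal P}\in\Cha^1(S^*),\qquad
\widehat\cL(f)=(F_f\times\mathrm{id})^*\widehat{\mathcal P}\in\Cha^1(S^*\times A).
\]
Their curvatures are $f\wedge f_0$ and $f\boxtimes\overline\alpha$. Using one copy of $A$ for each index $j\ge2$, we form
\begin{equation}\label{product}
\widehat D(f_1,f_0)\cdot\widehat\cL(f_2)\cdots\widehat\cL(f_d)\in\Cha^d(S^*\times A^{d-1}).
\end{equation}

\begin{lemma}\label{lem:skew}
The class \eqref{product} is alternating in $f_1,\dots,f_d$, up to classes $(0,u)$ in which $u$ is a sum of products of holomorphic and antiholomorphic one-forms.
\end{lemma}

\begin{proof}
Add \eqref{product} to the class obtained from it by a transposition. The sum is pulled back from a power of $A$, where it is a polynomial in canonically metrized symmetric line bundles and has curvature zero. The subring of the Chow ring of an abelian variety generated by symmetric divisors injects into cohomology \cite{OS}. So the sum has the form $(0,u)$ with $dd^cu=0$. Modulo the images of $\partial$ and $\db$, such a $u$ is translation invariant.
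\end{proof}

Let $U$ have signature $(d,1)$, and let $h$ be a rational frame over the CM point $y$. The frame splits $U$ into lines, and so splits the Weil representation into a tensor product. Applying $f$ to each factor turns $\Phi\in\cS(U)$ into a tensor
\[
\bm f(h,\Phi)=\Big(\sum f_1\wedge\cdots\wedge f_d\otimes f_0\Big)\otimes\epsilon(h)\in\bigwedge\nolimits^dM_+\otimes M_-\otimes L_y(\Qb).
\]
The exterior power here is that of the vector space $M_+$. By the definition of $L$, the tensor depends only on the unordered set of lines.

\subsection{Special divisors}

By a \emph{plane} we mean a hermitian space $P$ of signature $(1,1)$. For $\Phi\in\cS(P)$, the Kudla--Millson theta series is the closed $(1,1)$-form
\[
\theta_P(h,\Phi)=\sum_{a,b}\theta(h;z_{a1}w_b\otimes\Phi)\,\xi_a\wedge\overline\xi_b
\]
on $S$. By \eqref{identity one}, up to a fourth root of unity,
\begin{equation}\label{transgression}
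Y_1\theta_P(h,\Phi)=\partial\db\,\theta(h;1\otimes\Phi).
\end{equation}
If $h$ is rational, applying $\widehat D$ to $\bm f(h,\Phi)$ gives $\widehat D(h,\Phi)\otimes\epsilon(h)$, where the arithmetic divisor $\widehat D(h,\Phi)$ has curvature $\varpi^{-2}\theta_P(h,\Phi)$.

\begin{proposition}\label{prop:divisors}
There is a holomorphic modular form $D_P(\Phi)$ of weight $n$ on the disc of $P$, defined over $\Qb$ and valued in $\Pic(S)$, whose value at each CM point is $D(h,\Phi)\otimes\epsilon(h)$. If $P$ is isotropic, its $q$-expansion is a fixed multiple of the generating series $\sum_{m\ge0}Z(m,\Phi)q^m$ of special divisors.
\end{proposition}

\begin{proof}
Let $N\subset\Pic(S)$ be spanned by the classes $D(h,\Phi)$ and, if $P$ is isotropic, the classes $Z(m,\Phi)$. We first show that $N$ injects into $H^2(S(\C),\Qb)$.

Choose a split prime $p$ at which all data are unramified. Every Hecke operator at $p$ that vanishes on the multisets containing $[n-2]$ kills $\Phi$, by the unramified theta correspondence. It therefore kills $N$. No multiset \eqref{satake} contains $[n-2]$: compare absolute values, and use $x\ne1$ if $n=3$. So one of these operators is the identity on $\Pic^0(S^*)$. The kernel of the cycle class map on $\Pic(S)$ is the image of $\Pic^0(S^*)$, and injectivity follows.

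By \eqref{transgression}, the cohomology class of $\pi^{-1}\theta_P$ is a holomorphic modular form. At a rational frame its value is the class of $\Omega^nD(h,\Phi)$. As rational frames are dense, it lifts uniquely to a form valued in $N$, and this form is defined over $\Qb$. The $q$-expansion is known in cohomology by \cite{KM}, and hence holds in $N$.
\end{proof}

This is the version of the modularity theorem of \cite{BHKRY} that we need: on the generic fiber, at arbitrary level, and with the CM values identified.

\section{Gluing along special curves}\label{s:gluing}

In this section $U$ has signature $(d,1)$ with $d\ge2$. Fix an integral lattice $\Lambda\subset U$ and a neat congruence subgroup $\Gamma\subset\mathrm{SU}(U)$ preserving it. Each plane $P\subset U$ defines a disc $\cD_P\subset\cD$, with stabilizer $\Gamma_P$. Implied constants are independent of $P$.

Let $\vartheta$ be a smooth, bounded, $\Gamma$-invariant, $\db$-closed $(0,1)$-form on $\cD$ with values in $L$. A \emph{system of solutions} is a $\Gamma$-equivariant family of smooth sections $s_P$ of $L$ over the discs $\cD_P$, of moderate growth at the cusps, with $\db s_P=\vartheta|_{\cD_P}$. It is \emph{compatible} if any two of the sections agree at every CM point common to their discs. For $d=2$, it is \emph{orthogonally compatible} if they agree whenever the discs meet at a right angle.

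\subsection{A sampling inequality}

For $z\in\cD$ let
\[
\|x\|_z^2=Q(x)+2|(x,z)|^2/|Q(z)|
\]
be the majorant. Let $m(z)$ and $m_P(z)$ be its minima on the nonzero vectors of $\Lambda$ and of $\Lambda\cap P$. If $y\in\Lambda$ is negative, integrality gives
\begin{equation}\label{minimum}
m(y)\ge|Q(y)|^{-1}.
\end{equation}
Let $N(P)$ be the covolume of $\Lambda\cap P$ for $\|\cdot\|_z$, which is the same for all $z\in\cD_P$. A nonisotropic $x\in P$ determines a CM point $y_x\in\cD_P$: it is $\kk x$ if $x$ is negative, and $x^\perp\cap P$ if $x$ is positive.

\begin{lemma}\label{lem:sampling}
There is a constant $C$ with the following property. Let $\psi$ be a holomorphic modular form of weight $n$ for $\Gamma_P$, and put $N=N(P)$. For either sign, and all $z\in\cD_P$,
\[
|\psi(z)|\ll\Big(\frac{N^{1/2}}{m_P(z)}\Big)^{n/2}\max\big\{|\psi(y_x)|:x\in\Lambda\cap P,\ 0<\pm Q(x)\le CN^{1/2}\big\}.
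\]
\end{lemma}

\begin{proof}
We have $m_P(z)\ll N^{1/2}$, and $\|x\|_z^2\|x'\|_z^2\gg N$ for $\kk$-independent $x,x'\in\Lambda\cap P$. For a small constant $\delta>0$, the discs and horodiscs
\[
B_x=\{z\in\cD_P:\|x\|_z^2<\delta N^{1/2}\}
\]
attached to independent vectors therefore have disjoint closures. Let $R$ be the complement of their union. It is nonempty, and compact modulo $\Gamma_P$. Put $B=\sup_R|\psi|$.

The function $b(z)=\|x\|_z^2+|Q(x)|$ lies between $\|x\|_z^2$ and $2\|x\|_z^2$. It equals $2|(x',z)|^2/|Q(z)|$, where $x'=x$ if $Q(x)\le0$, and otherwise $x'\in P(\R)$ is orthogonal to $x$ with $Q(x')=-Q(x)$. So $b^{n/2}|\psi|$ is the absolute value of a holomorphic function. If $x$ is isotropic, that function is also holomorphic at the cusp. The maximum principle on each $B_x$ gives
\begin{equation}\label{holes}
|\psi(z)|\ll\big(N^{1/2}/m_P(z)\big)^{n/2}B\qquad(z\in\cD_P).
\end{equation}

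In particular $|\psi|\ll B$ within distance $1$ of $R$. By Cauchy's estimate there is a constant $\varepsilon>0$ such that $|\psi|$ varies by at most $B/2$ on the disc of radius $\varepsilon$ about any $z\in R$.

For $z\in R$, Minkowski's second theorem shows that $\Lambda\cap P$ has covering radius $O(N^{1/4})$ for $\|\cdot\|_z$. Take a vector of length $C'N^{1/4}$ in the line $z$, or in its orthogonal complement in $P(\R)$, and let $x$ be a nearest lattice vector. If the constant $C'$ is large, then $Q(x)$ has the desired sign, $|Q(x)|\ll N^{1/2}$, and $y_x$ is within $\varepsilon$ of $z$. So $B$ is at most twice the maximum in the statement. Now apply \eqref{holes}.
\end{proof}

\begin{proposition}\label{prop:growth}
If a system of solutions is compatible or orthogonally compatible, there is a constant $c$ such that
\[
|s_P(z)|\ll\big(N(P)/m(z)\big)^c
\]
for all planes $P$ and all $z\in\cD_P$.
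\end{proposition}

\begin{proof}
Identify $\cD_P$ with the unit disc and write $\vartheta|_{\cD_P}=\vartheta_0\,d\overline z$. The integral
\[
\frac1\pi\int_{|w|<1}\frac{\vartheta_0(w)}{z-w}\Big(\frac{1-|w|^2}{1-z\overline w}\Big)^{n-1}d\,\mathrm{area}(w)
\]
is a $\db$-primitive of $\vartheta|_{\cD_P}$, and its formation is $\mathrm{SU}(1,1)$-equivariant. At $z=0$ it is bounded by a multiple of $\int|w|^{-1}(1-|w|^2)^{n/2-2}$, which is finite as $n\ge3$. So $s_P$ differs from a holomorphic modular form by a uniformly bounded section.

Use the negative sign in Lemma \ref{lem:sampling} in the compatible case, and the positive sign in the orthogonal case. Let $B(N)$ be $1$ plus the maximum of $|s_P(y_x)|$ over the planes with $N(P)\le N$ and the vectors $x$ of the lemma. Only finitely many $\Gamma$-orbits are involved. The lemma gives
\begin{equation}\label{from samples}
|s_P(z)|\ll\big(N(P)^{1/2}/m(z)\big)^{n/2}B(N(P)).
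\end{equation}

We claim that each sample point $y_x$ lies on a disc $\cD_{P'}$ with $N(P')\ll N^{3/4}$ and $s_{P'}(y_x)=s_P(y_x)$. The lattice $\Lambda\cap x^\perp$ has covolume $O(|Q(x)|)$. In the orthogonal case we may take $P'=x^\perp$. In the compatible case $\Lambda\cap x^\perp$ contains some $x'\ne0$ with $Q(x')\ll|Q(x)|^{1/d}$, and we take $P'=\kk x+\kk x'$.

In both cases $y_x$ is spanned by a lattice vector of norm $O(N^{3/2})$. Apply \eqref{from samples} to $P'$ at $y_x$, and use \eqref{minimum}. This gives
\[
B(N)\ll N^{c_1}B(c_2N^{3/4})
\]
for constants $c_1$ and $c_2$. By iteration $B(N)$ grows at most polynomially, and \eqref{from samples} finishes the proof.
\end{proof}

\subsection{The gluing theorem}

\begin{theorem}\label{thm:gluing}
A compatible system of solutions is the restriction of a smooth $\Gamma$-invariant section $s$ of $L$ over $\cD$ with $\db s=\vartheta$.
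\end{theorem}

\begin{proof}
Trivialize $L$ holomorphically on the ball, and subtract from the system a smooth $\db$-primitive of $\vartheta$ on $\cD$. We obtain a function $\psi$ on the CM points that extends holomorphically to each $\cD_P$. We first show that $\psi$ is bounded on compact subsets of $\cD$. The implied constants below are uniform on a compact neighborhood of the given subset.

Fix a Euclidean norm on $U(\R)$. Let $y\in\Lambda$ have large length $\rho$ and span a point of that neighborhood. Put $T=\lfloor\rho^{1/4}\rfloor$, and write
\[
y=Ty'+y'',\qquad y',y''\in\Lambda,\quad|y''|\ll\rho^{1/4},\quad|y'|\asymp\rho^{3/4}.
\]
Set $y_u=y'+uy''$, so that $y_{1/T}$ spans the same line as $y$. For a small constant $c_0$, the points $y_u$ with $|u|\le c_0\rho^{1/2}$ stay in a fixed compact set. Either they all coincide, or they lie on a disc $\cD_P$ with $N(P)\ll\rho^2$. By Proposition \ref{prop:growth}, the function $u\mapsto\psi(y_u)$ is either constant, or holomorphic and $O(\rho^{2c})$ for $|u|\le c_0\rho^{1/2}$.

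Fix an integer $k\ge4c$. On $|u|\le k+1$ this function differs by $O(1)$ from its Taylor polynomial of degree $k$. The coefficients of the polynomial are controlled by its values at $0,\dots,k$. Hence
\[
|\psi(y)-\psi(y_0)|\ll T^{-1}\Big(1+\max_{u=0,\dots,k}|\psi(y_u)|\Big),
\]
and so
\[
1+|\psi(y)|\le\big(1+O(\rho^{-1/4})\big)\max_{u=0,\dots,k}\big(1+|\psi(y_u)|\big).
\]
The lattice vectors $y_0,\dots,y_k$ have length $O(\rho^{3/4})$, and their lines are at distance $O(\rho^{-1/2})$ from that of $y$. Iterate until the length falls below a large constant. The product of the factors is bounded, the total displacement is small, and only finitely many vectors remain. This proves local boundedness.

The CM points of $\cD_P$ are dense in it, so the extensions of $\psi$ to the discs are locally bounded, uniformly in $P$. Any two CM points lie on one of these discs. By Cauchy's estimate $\psi$ is locally Lipschitz, and extends continuously to $\cD$. Every complex line meeting the ball is a limit of lines containing discs $\cD_P$, so the extension is holomorphic. Add back the primitive. The resulting section is $\Gamma$-invariant by continuity.
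\end{proof}

\section{Riemann relations}\label{s:riemann}

In this section $U$ has signature $(2,1)$ and $\Phi\in\cS(U)$. By Lemma \ref{lem:skew}, the product \eqref{product} sends $\bm f(h,\Phi)$ to a class
\[
Z(h)\in\Ch^2(S^*\times A)\otimes L_y(\Qb).
\]

\subsection{The open Shimura variety}

\begin{proposition}\label{prop:riemann}
The restriction of $Z(h)$ to $S\times A$ depends only on the CM point $y$ below $h$.
\end{proposition}

\begin{proof}
Fix a linear form $\lambda$ on $\Ch^2(S\times A)$. For a plane $P\subset U$ write $\Phi=\sum\Phi_i\otimes\Phi_i'$ in $\cS(P)\otimes\cS(P^\perp)$, and put
\[
s_P=\sum_i\lambda\big(D_P(\Phi_i)\cdot\cL(f(\Phi_i'))\big).
\]
By Proposition \ref{prop:divisors}, $s_P(y)=\lambda Z(h)$ whenever $P$ is spanned by two lines of $h$. Thus the $s_P$ form an orthogonally compatible system with $\vartheta=0$. It suffices to show that they are the restrictions of one holomorphic section over $\cD$.

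\emph{Step 1: a formal Fourier--Jacobi series.} Write $U=\kk\ell\oplus\kk e\oplus\kk\ell'$, with $\ell$ and $\ell'$ isotropic and orthogonal to $e$, and $(\ell,\ell')=1$. Put $a_0=Q(e)$. The vectors $i\tau\ell+we+\ell'$ identify $\cD$ with the domain $\operatorname{Im}\tau>a_0|w|^2/2$, and they trivialize $L$.

For $w\in\kk$, let $n(w)$ be the rational unipotent element fixing $\ell$ and sending $(\tau,0)$ to $(\tau+ia_0|w|^2/2,w)$. The planes containing $\ell$ are the $P_w=n(w)e^\perp$. Expand
\[
s_{P_w}\big(n(w)(\tau,0)\big)=\sum_{m\ge0}c_m(w)e^{2\pi im\tau}.
\]
Here $m$ runs over a discrete subgroup of $\R$ independent of $w$, and $|c_m|$ is periodic for a lattice in $\kk$ independent of $m$.

In the mixed model, $\cS(U)$ is a space of $\cS(e)$-valued functions on $V(\A_f)$. The element $n(w)^{-1}$ acts on the value at a positive $x\in V$ by a Heisenberg operator $\rho_x(w)$, which involves only the factor $\cS_x(e)$. It acts trivially on the value at $0$, so $c_0$ is constant.

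For $m>0$, Proposition \ref{prop:divisors} expresses $c_m(w)$ as a finite sum over special divisors $Z(x,g_f)$. Here $x$ is a vector whose norm is determined by $m$, and $g_f\in G(\A_f)$ runs over a set independent of $w$. The term indexed by $g_f$ depends linearly on the restriction to the divisor of $F_f$, where
\[
f=f\big(\rho_x(w)(\omega(g_f)\Phi)(x)\big).
\]
By Lemma \ref{lem:restriction}, $c_m(w)$ is a linear combination, with constant coefficients, of functions $\theta_x(\rho_x(w)\Phi_x)$. These are classical theta functions of $w$: they are the Fourier--Jacobi coefficients of the holomorphic theta series on $\cD$ attached to the positive line $\kk x$. Hence
\[
c_m(w)=e^{-\pi a_0m|w|^2}\psi_m(w),
\]
where $\psi_m$ is an entire theta function of index $m$.

\emph{Step 2: convergence.} Cauchy's estimate on discs of radius $m^{-1/2}$ shows that $|c_m|$ has Lipschitz constant $O(m^{1/2}\sup|c_m|)$ on $\C$. So $\sup|c_m|\le2|c_m(w)|$ for some bounded $w\in\kk$ with denominator $O(m^{1/2})$. For this $w$, the covolume $N(P_w)$ is at most polynomial in $m$.

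Compute $c_m(w)$ by integrating along $\operatorname{Im}\tau=1/m$, and apply Proposition \ref{prop:growth}. It follows that $\sup|c_m|$ grows at most polynomially. Therefore
\[
\Psi_\ell(\tau,w)=\sum_m\psi_m(w)e^{2\pi im\tau}
\]
converges on all of $\cD$. It restricts to $s_P$ for every plane $P$ containing $\ell$.

\emph{Step 3: independence of the cusp.} Any two distinct isotropic lines can be written as $\kk\ell$ and $\kk\ell'$ above. The discs of $\kk\ell+\kk y$ and $\kk\ell'+\kk y$ meet at a right angle when $Q(y)=(\ell,y)(y,\ell')$. In coordinates this says $\tau=ia_0|w|^2$. So $\Psi_\ell=\Psi_{\ell'}$ at the CM points $(ia_0|w|^2,w)$ with $w\in\kk^\times$. These are dense in a totally real surface of $\cD$. Thus $\Psi=\Psi_\ell$ is independent of $\ell$, and restricts to $s_P$ for every isotropic plane $P$.

Finally let $P=e^\perp$ be any plane. An indefinite quaternary quadratic form represents every nonzero rational number, so $P$ contains vectors $y$ with $Q(y)=-Q(e)$. Their lines are dense in $\cD_P$. For each of them the plane $\kk e+\kk y$ is isotropic, and its disc meets $\cD_P$ at a right angle. Hence $s_P(y)=\Psi(y)$, and $s_P$ is the restriction of $\Psi$.
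\end{proof}

\subsection{The boundary}

Let $\iota:\partial S\to S^*$ be the inclusion of the boundary. Geometrically, $\partial S$ is a disjoint union of abelian varieties of dimension $n-2$ with anti-ample normal bundles. A divisor $Z$ on $\partial S\times A$ defines a holomorphic one-form
\[
\zeta_Z=\int_A\delta_Z\wedge\nu
\]
on $\partial S$, which depends only on the cohomology class of $Z$.

\begin{lemma}\label{lem:boundary}
If $h$ and $h'$ lie over the same CM point, then $Z(h)-Z(h')$ is represented by a divisor $Z$ on $\partial S\times A$ with $\zeta_Z=0$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:riemann} gives a representative $Z$ on $\partial S\times A$. The curvature of $Z(h)$ is built from the differential form $\sum f_1\wedge f_2\wedge f_0$. This form is the value at $y$ of a theta series, because its Fock polynomial transforms by the character defining $L$. So $Z$ is cohomologically trivial on $S^*\times A$, and $\iota_*\zeta_Z=0$ in cohomology. If $n\ge4$, restricting to $\partial S$ and applying hard Lefschetz gives $\zeta_Z=0$.

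If $n=3$, apply this to $V\oplus\kk x$, with $x$ positive, and to a Schwartz function $\Phi\otimes\Phi_x$. By Lemma \ref{lem:restriction}, the resulting class restricts on $S^*\times A$ to a multiple of $Z(h)-Z(h')$. Up to a nonzero constant, the multiplier is the value at $y$ of the theta series of $\kk x$, which is nonzero for suitable $\Phi_x$. Now pull back the divisor from the larger boundary.
\end{proof}

\section{Modularity on $\U(n,1)$}\label{s:modularity}

\subsection{An extension of the Chow group}

Put $X=S\times A^{n-1}$. The form $\eta^\sharp$ has top antiholomorphic degree on $S^*$, so it vanishes on every subvariety lying over a divisor of $S^*$. In particular, chains on the boundary have regulator zero. Let $Z^n(X)$ be the group of codimension $n$ cycles with coefficients in $\Qb$, and define
\[
\cE=\varinjlim\ \big(Z^n(X)\oplus\C\big)\big/\big\{(\operatorname{div}c,-\reg c):c\text{ a chain on }X\big\},
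\]
the limit being over levels. There is a linear map
\begin{equation}\label{to E}
\Cha^n(X^*)\to\cE,\qquad(Z,\mathfrak g)\mapsto\Big(Z|_X,\int\mathfrak g\wedge\eta^\sharp\Big).
\end{equation}

\begin{lemma}\label{lem:kernel}
The kernel of $\C\to\cE$ is $\cR$.
\end{lemma}

\begin{proof}
The kernel consists of the numbers $\reg c$, where $c$ is a chain on $X^*$ whose divisor lies on $\partial S\times A^{n-1}$. By pushing forward we may assume that $c$ is defined at the original level.

Hecke correspondences extend to finite flat correspondences on $S^*$ preserving the boundary. They act on cycles supported there through correspondences on $\partial S$. Their eigenvalues on $H^*(\partial S)$ are induced from automorphic forms on the Levi subgroup $\kk^\times\times\U(n-2)$. By (H2) there is a Hecke operator $T$ that is zero on $H^*(\partial S)$ and satisfies $\reg(Tc)=\reg c$ for all chains.

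Since $\partial S$ is a union of abelian varieties, Kimura's theorem \cite{Ki} shows that some power $T^k$ kills the Chow groups of $\partial S\times A^{n-1}$. So $\operatorname{div}(T^kc)=\operatorname{div}c'$ for a chain $c'$ on the boundary. Then $T^kc-c'$ has divisor zero and the same regulator as $c$.
\end{proof}

By Lemmas \ref{lem:skew} and \ref{lem:orthogonal}, the product \eqref{product} and the map \eqref{to E} define a linear map
\[
\kappa:\bigwedge\nolimits^nM_+\otimes M_-\to\cE.
\]
From now on $W$ has signature $(n,1)$, its ball is $\cD$, and $\Phi\in\cS(W)$.

\begin{proposition}\label{prop:independent}
The element $\kappa(\bm f(h,\Phi))\in\cE\otimes L_y(\Qb)$ depends only on the CM point $y$ below the rational frame $h$. We denote it by $\widehat\phi(y)$.
\end{proposition}

\begin{proof}
Any two orthogonal splittings of $y^\perp$ into lines are joined by a sequence of moves, each changing only two lines. So we may assume that the two frames differ only in $e_1$ and $e_2$.

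The difference is then a sum of images of classes $\widehat Z\cdot\widehat\cL(f_3)\cdots\widehat\cL(f_n)$. Here $\widehat Z\in\Cha^2(S^*\times A)$ has curvature zero, and its Chow class is as in Lemma \ref{lem:boundary}. Write $\widehat Z=(Z,\mathfrak g)$, with $Z$ on the boundary and $\zeta_Z=0$. The $(1,0)$-current $\mathfrak g'=\int_A\mathfrak g\wedge\nu$ on $S^*$ satisfies $dd^c\mathfrak g'=\pm\iota_*\zeta_Z=0$. It is therefore a holomorphic one-form plus a $\partial$-exact current. The image of the product in $\cE$ is the image of the number
\[
\pm\int_{S^*}\mathfrak g'\wedge f_3\wedge\cdots\wedge f_n\wedge\overline\eta,
\]
which vanishes by Lemma \ref{lem:orthogonal}.
\end{proof}

\subsection{The theta lift}\label{ss:theta}

Let $\Delta_1,\dots,\Delta_n$ be the maximal minors of the $(n-1)\times n$ matrix $(z_{aj})$, with the signs of cofactors. Define
\begin{equation}\label{Theta}
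\Theta(h)=\varpi^{1-n}\sum_{j=1}^n\Big(\int_S\theta(h;\Delta_j\otimes\Phi)\,\xi_1\wedge\cdots\wedge\xi_{n-1}\wedge\overline\eta\Big)\,\overline\upsilon_j.
\end{equation}
The minors transform under $\U(n)$ by the determinant times the dual of the standard representation. So $\Theta$ is an $L$-valued $(0,1)$-form on the Shimura variety $Y$ of $H$, at any neat level fixing $\Phi$. On the component indexed by $h_f\in H(\A_f)$ one replaces $\Phi$ by $\omega(h_f)\Phi$, and we do the same for $\widehat\phi$.

By \eqref{identity two}, the polynomial $Y_j\Delta_l-Y_l\Delta_j$ lies in the sum of the images of the $X_a$. As $X_a\overline\eta=0$, integration by parts gives $\db\Theta=0$. By (H2), the theta lift of $\sigma$ to the anisotropic kernel of $W$ vanishes. So $\Theta$ is cuspidal, by Rallis's tower property. Rapidly decreasing forms compute the cohomology of $L(-\partial Y)$ \cite{Ha1}, and hence $\Theta$ has a class
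\[
[\Theta]\in H^1\big(Y^*_\C,L(-\partial Y)\big).
\]

\begin{proposition}\label{prop:curves}
There is a constant $c_0\in\Qb^\times$ with the following property. For every plane $P\subset W$ and all CM points $y\in\cD_P$,
\[
\widehat\phi(y)=\Psi_P(y)+J_P(y)\quad\text{in }\cE\otimes L_y(\Qb).
\]
Here $\Psi_P$ is a holomorphic modular form defined over $\Qb$ and valued in $\cE$, and $J_P$ is a smooth $\Gamma_P$-invariant section of $L$, of moderate growth, with $\db J_P=c_0\Theta|_{\cD_P}$.
\end{proposition}

\begin{proof}
Fix a rational frame of $P^\perp$. By linearity we may assume that $\Phi$ is the tensor product of some $\Phi_P\in\cS(P)$ with Schwartz functions defining one-forms $f_2,\dots,f_n$. For an arithmetic divisor $\widehat D=(D,\mathfrak g)$ on $S^*$, the image in $\cE$ of $\widehat D\cdot\widehat\cL(f_2)\cdots\widehat\cL(f_n)$ has the form
\begin{equation}\label{star}
\Big(\text{a cycle lying over }D,\ \int_{S^*}\mathfrak g\,\beta\Big),\qquad\beta=\pm f_2\wedge\cdots\wedge f_n\wedge\overline\eta.
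\end{equation}
Indeed, the other term of the star product is supported over $D$, where $\eta^\sharp$ vanishes.

By Lemma \ref{lem:orthogonal} we can write $\beta=dd^c\gamma$, with $\gamma$ a smooth $(n-2,n-2)$-form on $S^*$. The classes of the boundary components are linearly independent. After adding a closed form, we may assume that $\gamma$ has integral zero on each of them. Then $\iota^*\gamma=dd^c\gamma'$ for a form $\gamma'$ on $\partial S$. Extending $\gamma'$ and subtracting, we arrange that $\iota^*\gamma=0$. As a form on $S$, such a $\gamma$ is rapidly decreasing together with its derivatives.

Subtract $\int c_1(\widehat D)\wedge\gamma$ from \eqref{star}, and call the result $I_\gamma(D)\in\cE$. It is independent of $\mathfrak g$. By Green's equation it vanishes when $D$ is a boundary component. So $I_\gamma$ is a linear map on $\Pic(S)$. Taking $\widehat D=\widehat D(h,\Phi_P)$ gives the required formula, with
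\[
\Psi_P=I_\gamma(D_P(\Phi_P)),\qquad J_P(h)=\pi^{-1}\int_S\theta_P(h,\Phi_P)\wedge\gamma.
\]
Recall that $dd^c=(i/2\pi)\partial\db$. By \eqref{transgression} and integration by parts,
\[
Y_1J_P(h)=c_0\int_S\theta(h;1\otimes\Phi_P)\,f_2\wedge\cdots\wedge f_n\wedge\overline\eta
\]
for a universal $c_0\in\Qb^\times$. The integral is the coefficient of $\overline\upsilon_1$ in \eqref{Theta}.
\end{proof}

\subsection{Proof of Theorem \ref{ThmB}}

The local solutions of $\db J=c_0\Theta$ that decrease rapidly at the boundary form a torsor $\cT$ under $L(-\partial Y)$ on $Y^*(\C)$. By GAGA it is algebraic. We regard it as a torsor on $Y^*_{\Qb}$ under $L(-\partial Y)\otimes_{\Qb}\C$. Over a CM point $y$, evaluation identifies the fiber of $\cT$ with $L_y(\C)$. Let $o(y)$ be the element with value $0$.

Let $\lambda:\C\to\Qb$ be a $\Qb$-linear form vanishing on $\cR$. We must show that $\lambda[\Theta]=0$. By Lemma \ref{lem:kernel} we may extend $\lambda$ to $\cE$. Let $\cT_\lambda$ be the $L$-torsor on $Y^*_{\Qb}$ obtained by pushing out $\cT$ along $\lambda$ and along $L(-\partial Y)\subset L$. At each CM point put
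\[
s(y)=\lambda_*o(y)+\lambda\widehat\phi(y)\in\cT_{\lambda,y}.
\]

Since $J_P$ has moderate growth, it defines a section $\lambda_*J_P$ of $\cT_\lambda$ over the smooth compactification of $\Gamma_P\backslash\cD_P$. By Proposition \ref{prop:curves}, the section $\lambda_*J_P+\lambda\Psi_P$ has value $s(y)$ at every CM point of $\cD_P$.

Choose a smooth section $s_0$ over $Y^*(\C)$ of the $L(-\partial Y)$-torsor $\lambda_*\cT$. The form $\vartheta=-\db s_0$ is bounded for the invariant metrics, and the sections $\lambda_*J_P+\lambda\Psi_P-s_0$ form a compatible system of solutions. By Theorem \ref{thm:gluing}, $s$ extends to a holomorphic section of $\cT_\lambda$ over $Y(\C)$.

Near a boundary point, use the standard coordinates $(q,w)$, in which $\partial Y$ is given by $q=0$. Subtract a local section of $\cT_\lambda$ from $s$, and expand the difference as a Laurent series in $q$. For a dense set of $w$, the $q$-disc over $w$ lies on a special curve, and there the series has no polar part. So $s$ extends over $Y^*(\C)$, and $\cT_\lambda$ is trivial.

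It follows that $\lambda[\Theta]$ lies in the image of the Hecke equivariant map
\[
H^0(\partial Y,L)\to H^1\big(Y^*,L(-\partial Y)\big).
\]
The eigenvalues on the source are induced from $\kk^\times\times\U(n-1)$, so they belong to isobaric sums with at least three summands. Hecke operators are defined over $\Qb$, so $\lambda[\Theta]$ has the same eigenvalues as $\Theta$. These belong to the sum of a character and a cuspidal representation of $\GL_n$. Hence $\lambda[\Theta]=0$. \qed

\section{Calculation of the regulator}\label{s:value}

\subsection{A rational class in the dual space}

Fix a rational frame $g$ of $V$ and a second function $\Phi'\in\cS(W)$. Let $\bm c$ be the $(0,n-1)$-form on $Y$, with values in $\Omega_Y^n\otimes L^{-1}$, whose coefficients are the complex conjugates of the functions $\theta(g,h;\Delta_j\otimes\Phi')$. With suitable signs, $\int_Y\Theta\wedge\bm c\sim\varpi^{1-n}I$, where
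\begin{equation}\label{I}
I=\sum_j\int_Y\Big(\int_S\theta(g',h;\Delta_j\otimes\Phi)\,\overline{\eta(g')}\,dg'\Big)\overline{\theta(g,h;\Delta_j\otimes\Phi')}\,dh.
\end{equation}
The invariant measures here are Lebesgue measure at the centers of the balls.

\begin{proposition}\label{prop:pairing}
We have $\pi^{1-n}\Omega^{1-n^2}I\in\cR$.
\end{proposition}

\begin{proof}
The frame $g$ splits $V$ into lines. Accordingly $\bm c$ is a sum of products
\[
\overline g_1\wedge\cdots\wedge\overline g_{n-1}\cdot\theta_0.
\]
Here $g_a=\sum_j\theta(z_{aj}\otimes\Phi_a')\upsilon_j$ is a holomorphic theta one-form on $Y^*$, and $\theta_0$ is the conjugate of the theta function of the negative line with Fock polynomial $1$. By \eqref{fock}, $\theta_0$ is a holomorphic modular form, so it is a section of $\Omega^n_{Y^*}(\partial Y)\otimes L^{-1}$. Thus $\bm c$ defines a class in the Serre dual of $H^1(Y^*_\C,L(-\partial Y))$.

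By Lemma \ref{lem:periods} for $W$, the periods of $g_a$ lie in $\pi^{1/2}\Omega^{(n+1)/2}\Qb$. On an elliptic curve with CM by $\kk$, an antiholomorphic form represents an algebraic class in $H^1(\mathcal O)$ exactly when its periods lie in $\Omega^{-1}\Qb$. So $\overline g_a$ is $\pi^{1/2}\Omega^{(n+3)/2}$ times an algebraic class.

The values of $\theta_0$ at rational frames lie in $\Omega^{(n+1)/2}\Qb$. By \S\ref{ss:algebraic}, those of an algebraic section lie in $(\pi\Omega)^n\Qb$. Altogether, the class
\[
\pi^{(n+1)/2}\,\Omega^{-(n-1)(n+2)/2}\,[\bm c]
\]
is defined over $\Qb$. The Serre duality pairing is $(2\pi i)^{-n}\int_Y$ \cite{Ha1}. Now apply Theorem \ref{ThmB} and collect the powers of $\pi$ and $\Omega$.
\end{proof}

\subsection{The inner product formula}

We now choose $W$. At a nonsplit prime, the first occurrences of $\sigma_p$ in the two Witt towers of the parity of $n+1$ have dimensions adding up to $2n+2$ \cite{SZ}. So $\sigma_p$ lifts to at least one space of dimension $n+1$, and by (H3) it lifts to both when $p=p_0$. At split primes it always lifts, and at almost all primes it lifts to the unramified space. Using the freedom at $p_0$, we find a global $W$ of signature $(n,1)$ such that the local lift of $\sigma_p$ is nonzero at every finite prime.

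\begin{proposition}\label{prop:rallis}
For this $W$ there are $\Phi$, $\Phi'$ and $g$ such that
\[
I\sim\pi^{3n-1-(n+1)(n+2)/2}\cdot\Omega^{2n-2}\cdot L(1,\Pi\otimes\chi^{-1}).
\]
\end{proposition}

\begin{proof}
View \eqref{I} as a function of $g\in G(\A)$. Its conjugate $\overline I$ is an automorphic form with the same Hecke eigenvalues as $\sigma$, and so is cuspidal by (H2). Its inner product with a cusp form $\eta'$ is an inner product of the theta lifts of $\eta$ and $\eta'$. By Howe duality, $\overline I$ is $\sigma$-isotypic.

Apply the Rallis inner product formula \cite{GQT} to the cuspidal lift from $n$ to $n+1$ variables. It holds for every irreducible subspace of the isotypic component, and hence by polarization for all of it. Give $G(\A_f)$ a measure in which compact open subgroups have rational volume. The volume of $Y$ lies in $\pi^n\Q$, while the Tamagawa number of $H$ is $2$. For factorizable data and a large finite set $\Sigma$ of primes, the formula reads
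\begin{equation}\label{rallis}
I\sim\pi^n\cdot\frac{L^\Sigma(1,\Pi\otimes\chi^{-1})}{\prod_{i=2}^{n+1}L^\Sigma(i,\chi_\kk^i)}\cdot Z_\infty\cdot\overline{(Z_\Sigma\eta)(g)}.
\end{equation}
Here $\chi_\kk$ is the quadratic character of $\kk$, and
\[
Z_\Sigma=\prod_{p\in\Sigma}\int_{G(\Q_p)}\overline{\langle\omega(x)\Phi_p,\Phi_p'\rangle}\,\sigma_p(x)\,dx.
\]
The scalar $Z_\infty$ is the corresponding archimedean integral for unit vectors.

The local integrals converge because $\sigma$ is tempered. They preserve $\Qb$-structures, since doubling integrals of algebraic data are rational functions of $p^{-s}$ over $\Qb$ \cite[\S3]{Ha2}. They are not identically zero, because the local lifts are nonzero \cite[\S11]{GQT}. As $\sigma$ is irreducible, we can choose $\Phi$ and $\Phi'$ so that $Z_\Sigma\eta$ is a nonzero algebraic $(n-1)$-form. After translating $\Phi'$ by $G(\A_f)$, it is nonzero at some rational frame $g$. By \S\ref{ss:algebraic},
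\[
(Z_\Sigma\eta)(g)\sim(\pi\Omega^2)^{n-1}.
\]

To compute $Z_\infty$, note that $\Delta_j$ and $\eta$ transform by the same character of the maximal compact subgroup of $G(\R)$. Consider the transvection that moves the center of the ball to radius $r$ in the direction $\xi_1$. By \eqref{fock} it acts separately on the $n+1$ pairs of variables $(z_{1l},v_l)$ and $(w_1,t)$. In each pair, the vectors $1$ and $z_{1l}$ are lowest weight vectors for $\mathrm{SU}(1,1)$, of weights $1$ and $2$. Since $\Delta_j$ is linear in the $z_{1l}$, its matrix coefficient is $(1-r^2)^{(n+2)/2}$. The matrix coefficient of $\eta$ is $(1-r^2)^{n/2}$, and the invariant measure is $(1-r^2)^{-n}$ times Lebesgue measure. So
\[
Z_\infty=\int_{x\in\C^{n-1},\ |x|<1}(1-|x|^2)\,dx=\frac{\pi^{n-1}}{n!}.
\]

Finally $L^\Sigma(i,\chi_\kk^i)\sim\pi^i$, and the omitted Euler factors of $L(1,\Pi\otimes\chi^{-1})$ are nonzero algebraic numbers. Substitute these values into \eqref{rallis}.
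\end{proof}

\subsection{Proof of Theorem \ref{ThmA}}

Propositions \ref{prop:pairing} and \ref{prop:rallis} give
\[
\pi^{-(n^2-n+2)/2}\cdot\Omega^{-(n-1)^2}\cdot L(1,\Pi\otimes\chi^{-1})\in\cR.
\]
The $L$-value is nonzero by the theorem of Jacquet and Shalika. The representation $\Pi\otimes\chi^{-1}$ is conjugate self-dual, so its functional equation gives
\[
L(1,\Pi\otimes\chi^{-1})\sim\pi^nL'(0,\Pi\otimes\chi^{-1}).
\]
As $\cR$ is a $\Qb$-vector space, the theorem follows. \qed

\section{Appendix: two calculations}\label{s:appendix}

\subsection{Identities in the Fock model}

For signature $(1,1)$, the formulas \eqref{fock} give
\begin{equation}\label{identity one}
Y_1(z_{a1}w_b)=\delta_{ab}+z_{a1}w_bv_1t=X_a(w_bt)=X_a\overline X_b\,1.
\end{equation}
For signature $(n,1)$ we have $Y_j\Delta_l=tv_j\Delta_l$. The minors satisfy
\[
\sum_az_{ai}\frac{\partial\Delta_l}{\partial z_{aj}}=\delta_{ij}\Delta_l-\delta_{il}\Delta_j.
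\]
Multiply by $tv_i$ and sum over $i$. No variable $w_a$ occurs, so
\begin{equation}\label{identity two}
Y_j\Delta_l-Y_l\Delta_j=\sum_aX_a\Big(t\,\frac{\partial\Delta_l}{\partial z_{aj}}\Big).
\end{equation}

\subsection{Comparison with Beilinson's conjecture}\label{ss:beilinson}

This subsection is not used in the proofs. We assume in it that the motive of $\Pi$ exists with its expected properties, and in particular that its determinant has the periods of the corresponding Hecke character.

Let $M$ be the part of $H^{2n-2}(X^*)(n-1)$ cut out by $\sigma$ and $\overline\alpha^{\otimes(n-1)}$. It has weight $0$, Hodge types $(-i,i)$ for $0\le i<n$, and $L$-function $L(s,\Pi\otimes\chi^{-1})$. Let $u_i$ be a vector of type $(-i,i)$ that is algebraic in the graded de Rham realization. Put $q_i=\langle u_i,u_i\rangle$ for the hermitian Betti pairing. Let $\delta$ be the determinant of the $u_i$ in a Betti basis, so that $\prod q_i\sim|\delta|^2$.

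The dual of $M$ is its conjugate, whose $F^1$ contributes the vectors $u_i/q_i$ with $i\ge1$. If the regulator of $\xi$ has component $\rho u_0$, Beilinson's determinant is therefore
\[
\frac{\rho\,\delta}{q_1\cdots q_{n-1}}\sim\frac{\rho\,q_0}{\overline\delta}.
\]
Relative to the Betti structure of $M$ we may take $u_0=(\pi\Omega)^{1-n}\,\eta\boxtimes\overline\alpha^{\boxtimes(n-1)}$. Hence $\rho q_0\sim(\pi\Omega)^{1-n}\reg(\xi)$. The determinant of $M$ has type $(-k,k)$ with $k=n(n-1)/2$, so $\delta\sim(\pi\Omega^2)^{-k}$. The conjecture thus predicts
\[
L'(0,M)\sim\pi^{(n-1)(n-2)/2}\cdot\Omega^{(n-1)^2}\cdot\reg(\xi),
\]
which is the formula of Theorem \ref{ThmA}.

\end{document}
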